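\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\T}{\operatorname{T}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Exponential mixing of geodesic flows for negatively curved manifolds with a pressure gap at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a non-elementary manifold of pinched negative curvature with bounded derivatives of curvature, and let $F$ be a bounded H\"older potential. Suppose that $M$ is a surface, or is locally symmetric, or that no open piece of its limit set lies in a hypersurface. We prove that the Gibbs measure of $F$ is finite and exponentially mixing if and only if $F$ has a pressure gap at infinity. Geometric finiteness is not assumed. Some hypothesis on $M$ is necessary: we construct a convex cocompact $3$-manifold, with curvature arbitrarily close to $-1$, whose length spectrum is arithmetic. The proof of exponential mixing combines a coding with overlaps and a fractal uncertainty principle for non-conformal, non-doubling measures.
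\end{abstract}

\section{Introduction}
\subsection{Exponential mixing of the geodesic flow}
Let $X$ be a complete simply connected Riemannian manifold of dimension $d+1\ge2$, with sectional curvature in $[-\kappa^2,-1]$ and with each covariant derivative of the curvature tensor bounded. Let $\Gamma$ be a non-elementary, torsion-free discrete group of isometries with limit set $\Lambda$, and set $M=\Gamma\backslash X$. Write $(g_t)$ for the geodesic flow on $\T^1(M)$.

To a bounded H\"older function $F$ on $\T^1(M)$ one attaches its pressure $\delta(F)$, its pressure at infinity $\delta^\infty(F)$, and a Gibbs measure $m_F$, which we normalize when it is finite. For $F=0$ this is the Bowen--Margulis--Sullivan measure. The potential is \textbf{strongly positively recurrent (SPR)} if $\delta^\infty(F)<\delta(F)$.

The geodesics issuing from $y\in\partial X$ identify $\partial X\setminus\{y\}$ with a horosphere centered at $y$. We call $\Lambda$ \textbf{nondegenerate} if, for every $y\in\Lambda$, no nonempty relatively open subset of $\Lambda\setminus\{y\}$ is sent into a $C^2$ hypersurface of this horosphere. This holds when $\Lambda=\partial X$, in particular when $M$ has finite volume. It also holds for every surface, because $\Lambda$ has no isolated point.

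\begin{thm}\label{main}
Assume that $\Lambda$ is nondegenerate or that $M$ is locally symmetric. The following are equivalent.
\begin{enumerate}[(i)]
\item $F$ is strongly positively recurrent.
\item $m_F$ is finite, and there is $\eta>0$ such that for all bounded Lipschitz functions $f_1,f_2$ on $\T^1(M)$ and all $t>0$,
\[\int f_1\cdot f_2\circ g_t\dd m_F=m_F(f_1)m_F(f_2)+O\big(\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}e^{-\eta t}\big).\]
\end{enumerate}
The implication (ii)$\Rightarrow$(i) needs neither assumption.
\end{thm}

Here $\|\cdot\|_{\rm Lip}$ is the supremum norm plus the Lipschitz constant. The rate $\eta$ is not explicit.

For geometrically finite real hyperbolic manifolds and $F=0$, exponential mixing is due to Naud \cite{Na} and Stoyanov \cite{St1} when there are no cusps, to Mohammadi--Oh \cite{MO} and Edwards--Oh \cite{EO} when $\delta(0)>d/2$, and to Li--Pan \cite{LP} when there are cusps. Khalil \cite{Kh} treated all geometrically finite locally symmetric spaces, with finer information on resonances than we obtain. Frame flows and congruence covers are studied in \cite{LPS,Sa}. In all these cases the zero potential is SPR \cite{DOP,ST}. For compact manifolds of variable curvature, the work of Dolgopyat \cite{Do} and Liverani \cite{Li} has been extended to all Gibbs measures in a preprint of Stoyanov \cite{St2}.

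To our knowledge, Theorem \ref{main} is new for geometrically infinite manifolds (see \cite{ST} for SPR examples), for cusps of variable curvature, and for general potentials on hyperbolic manifolds with cusps. So is the necessity of the pressure gap. For diffeomorphisms, the link between strong positive recurrence and exponential mixing is developed in \cite{BCS}.

\subsection{Arithmetic length spectrum}
One would like to delete the first sentence of Theorem \ref{main}. This would imply that the lengths of the closed geodesics of $M$ always generate a dense subgroup of $\R$, a property equivalent to topological mixing on the non-wandering set \cite{Da}. The property is known for surfaces, for manifolds with cusps and for locally symmetric spaces (see \cite{Da,Ki,PPS}), and has been conjectured in general. We show that it can fail.

\begin{thm}\label{example}
For every $\eps>0$ there is a smooth complete convex cocompact $3$-manifold, with free fundamental group of rank two, which is hyperbolic outside a compact set, has curvature in $[-1-\eps,-1+\eps]$, and all of whose closed geodesics have length in $\ell\,\mathbb Z$ for one $\ell>0$. On this manifold every potential is SPR and no Gibbs measure is mixing.
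\end{thm}

We do not claim that nondegeneracy is necessary for exponential mixing. Degenerate limit sets in variable curvature are not classified here.

\subsection{On the proof of the main theorem}
The coding of \cite{LP} is a partition built from the structure of cusps. We use instead a partition of unity, in the spirit of Connell--Muchnik \cite{CM} and of Li's appendix to \cite{LNP}. Its exponential tail comes from the fact that an SPR pressure drops when a bump function is subtracted from the potential.

A Dolgopyat-type estimate then reduces to a bilinear bound for the kernel $e^{-2ib(y|x)}$, where $(y|x)$ is the Gromov product. The Gromov product is only H\"older. However, by the first variation formula, it agrees at the relevant scale with a smooth function, up to separate functions of $y$ and $x$ and a quadratic error; compare \cite[Lemma B.7]{Li}. This leaves a polynomial phase.

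The main difficulty is that the measures are not doubling and the dynamics is not conformal. Proposition \ref{regular} shows that, along most orbits and at frequent times, all functions of a given finite dimensional space are controlled by a jet of low order. It uses a volume comparison and generalized Wronskians as in Roth \cite{Ro}. At these times we run an induction on scales modeled on Dyatlov--Jin \cite{DJ}. The use of large deviations for good scales follows Tsujii--Zhang \cite{TZ}. The converse implication is an analogue of Kendall's renewal theorem \cite{Ke}.

\medskip\noindent\textbf{Organization of the paper.}
\begin{itemize}
\item Section \ref{s:pre} recalls background, and Section \ref{s:red} reduces to nondegenerate limit sets.
\item Section \ref{s:flow} states the coding and relates it to the flow. Section \ref{s:code} constructs it.
\item Section \ref{s:reg} studies regular words, and Section \ref{s:dol} proves the spectral estimate.
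\item Section \ref{s:mix} proves (i)$\Rightarrow$(ii), and Section \ref{s:conv} proves (ii)$\Rightarrow$(i).
\item Section \ref{s:ex} proves Theorem \ref{example}.
\end{itemize}

\noindent\textbf{Notation.} The positive constants $C,c$ may change from line to line. We write $f\ll g$ for $f\le Cg$, and $f\approx g$ for $f\ll g\ll f$. The norm $\|h\|_{C^K}$ is the largest supremum of a partial derivative of order at most $K$, and $j^kh(z)$ is the $k$-jet of $h$ at $z$.

\section{Preliminaries on negative curvature and Gibbs measures}\label{s:pre}
\subsection{Negative curvature}
Fix $o\in X$ and put $|\gamma|=d(o,\gamma o)$. Let $\beta_\xi$ be the Busemann function at $\xi$ vanishing at $o$, let $(\cdot|\cdot)$ be the Gromov product at $o$, and give $\partial X$ the visual metric $e^{-(\cdot|\cdot)}$. Set $\Delta(y,x)=-2(y|x)$. This equals $\beta_y+\beta_x$ along the geodesic $(y,x)$. We freely use the exponential convergence of geodesics and the resulting H\"older estimates \cite[Chapters 2--3]{PPS}, together with three standard facts.
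\begin{enumerate}[(G1)]
\item The derivatives of each positive order of $d(\cdot,\cdot)$ are bounded on $\{d\ge1\}$, and horospheres are uniformly smooth. The projection $\pi$ from a horosphere to the one at distance $t$ closer to its center satisfies $\|D\pi\|_{C^K}\le C_Ke^{-t}$ and $\|(D\pi)^{-1}\|\le e^{\kappa t}$.
\item Along a geodesic, let $J(t)$ be the normal Jacobi tensor with $J(0)=0$ and $J'(0)=\mathrm{Id}$. The mixed Hessian of $d$ at the points of parameters $0$ and $t$ is $-J(t)^{-1}$. For $1\le t\le t'$ we have $e^{-Ct}\ll\|J(t)^{-1}\|\ll e^{-t}$ and $\|J(t')^{-1}\|\ge e^{-C(t'-t)}\|J(t)^{-1}\|$.
\item If the broken geodesic through $y\in\partial X$, $q,p\in X$ and $x\in\partial X$ turns by at most a small angle $\theta$ at $q$ and at $p$, then
$\Delta(y,x)=\beta_y(q)+d(q,p)+\beta_x(p)+O(\theta^2)$.
\end{enumerate}
Fact (G1) is the unstable manifold theorem with uniform constants, applied to spheres and horospheres. It bounds the derivatives of $d$ in each variable, and elliptic regularity gives the mixed derivatives. Fact (G2) follows from Riccati comparison. Fact (G3) follows by comparing the two hinges, one after the other, with hinges in $\mathbb H^2$.

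\subsection{Gibbs measures}
The pressure $\delta(F)$ is the critical exponent of $\sum_\gamma\exp\int_o^{\gamma o}(F-s)$. Given a compact set $\mathcal K\subset X$, restrict the sum to those $\gamma$ for which some segment from $\mathcal K$ to $\gamma\mathcal K$ meets $\Gamma\mathcal K$ only in $\mathcal K\cup\gamma\mathcal K$. The infimum over $\mathcal K$ of the resulting exponents is $\delta^\infty(F)$. Subtracting a constant from $F$, we assume $\delta(F)=0$.

The Patterson measure $\mu$ of $F$ has support $\Lambda$ and satisfies
\[\mu(\gamma Y)=\int_Ye^{\Theta_\gamma}\dd\mu,\qquad \Theta_\gamma(\xi)=\lim_{z\to\xi}\Big(\int_{\gamma^{-1}o}^zF-\int_o^zF\Big).\]
Hence the shadow from $o$ of the unit ball about $\gamma o$ has measure $\ll\exp\int_o^{\gamma o}F$. In Hopf coordinates, $\dd m_F=\varrho(y,x)\dd\mu^-(y)\dd\mu(x)\dd t$. Here $\mu^-$ is the Patterson measure of the flipped potential, and $\varrho$ is positive and locally H\"older. We use the following results.
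\begin{enumerate}[(P1)]
\item \cite[Chapters 5--6]{PPS} The pressure is the supremum of $h(m)+\int F\dd m$ over invariant probability measures $m$. If $m_F$ is finite, then it is ergodic, attains the supremum, and is supported on the whole non-wandering set $\Omega$.
\item \cite[Theorems 1.2 and 1.4]{GNST} The pressure at infinity is the largest limit of $h(m_n)+\int F\dd m_n$ along sequences of invariant probability measures escaping to infinity. If $F$ is SPR, then $m_F$ is finite.
\item \cite[Theorem 1.6]{GNST} Let $m_F$ be finite. Then $F$ is SPR if and only if there are $T_0>0$ and a compact set $\mathcal K\subset M$, whose interior meets a closed geodesic, such that the vectors over $\mathcal K$ that avoid $\mathcal K$ during $[T_0,T]$ have measure $O(e^{-cT})$.
\end{enumerate}
If $m_F$ is finite, then by ergodicity, for $\mu$-almost every $\xi$ all rays tending to $\xi$ equidistribute towards $m_F$. We call such $\xi$ \emph{generic}.

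\begin{lem}\label{drop}
Let $F$ be SPR, and let $V\ge0$ be a bounded H\"older function which is not identically zero on $\Omega$. Then $\delta(F-V)<\delta(F)$.
\end{lem}
\begin{proof}
Otherwise $\delta(F-V)=\delta(F)>\delta^\infty(F)\ge\delta^\infty(F-V)$, so $F-V$ is SPR. Its Gibbs measure $m$ has support $\Omega$, so $h(m)+\int F\dd m=\delta(F)+\int V\dd m>\delta(F)$. This contradicts (P1).
\end{proof}

\section{Reduction to the nondegenerate case}\label{s:red}
Suppose that $X$ is symmetric. Since $\Gamma$ is non-elementary, its Zariski closure is reductive. It preserves a totally geodesic rank one subspace $Y$ with $\Lambda\subset\partial Y$, and acts transitively on $\partial Y$. Thus $\Lambda$ is Zariski dense in $\partial Y$. All invariant probability measures live on $\T^1(\Gamma\backslash Y)$. By (P1) and (P2), replacing $X$ by $Y$ changes neither $m_F$ nor the SPR property. So the following lemma reduces Theorem \ref{main} to the nondegenerate case.

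\begin{lem}
If $X$ is symmetric and $\Lambda$ is Zariski dense in $\partial X$, then $\Lambda$ is nondegenerate.
\end{lem}
\begin{proof}
All horospheres induce the usual smooth structure on $\partial X$. Suppose that a $C^2$ function $h$ with nowhere vanishing differential vanishes on an open piece of $\Lambda$. This piece contains the attracting point of a loxodromic element $\gamma\in\Gamma$.

Use exponential coordinates $(z_1,z_2)$ on the complement of the repelling point, with the attracting point at $0$. Then $\gamma(z_1,z_2)=(\lambda k_1z_1,\lambda^2k_2z_2)$, where $\lambda<1$ and the $k_i$ are orthogonal. Let $n\to\infty$ along a sequence with $k_i^n\to\mathrm{Id}$. If $\partial_{z_1}h(0)\ne0$, then $\lambda^{-n}h\circ\gamma^n$ converges to a nonzero linear form. Otherwise $\partial_{z_2}h(0)\neq0$, and $\lambda^{-2n}h\circ\gamma^n$ converges to a nonzero polynomial. In both cases the limit vanishes on $\Lambda$, contrary to Zariski density.
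\end{proof}

From now until the end of Section \ref{s:mix}, $F$ is SPR and $\Lambda$ is nondegenerate.

\section{The geodesic flow and the boundary maps}\label{s:flow}
\subsection{The symbolic model}
Choose $o$ to be the base point of a vector $v_0$ whose endpoints $v_0^\pm$ lie in $\Lambda$. Let $B$ be a small closed ball about $0$ in $v_0^\perp\cong\R^d$, identified with the disc $S=\exp_o(B)$. Choose small compact neighborhoods $U^\pm$ of $v_0^\pm$ in $X\cup\partial X$. Then the geodesic from $y\in U^-$ to $x\in U^+$ crosses $S$ once, at a point $\zeta(y,x)\in\frac12B$, and geodesics from $U^\pm$ to $S$ are uniformly transverse to $S$.

Let $O^\pm$ be open neighborhoods of $v_0^\pm$ with closure in the interior of $U^\pm$, and put
\[\cG=\{\gamma\in\Gamma:\ \gamma o\in O^+,\ \gamma^{-1}o\in O^-,\ |\gamma|\ge\ell_0\}.\]
For large $\ell_0$, each $a\in\cG$ satisfies $a(U^+\cup S)\subset U^+$ and $a^{-1}(U^-\cup S)\subset U^-$. A word $w=a_1\cdots a_n$ in $\cG$ has $\#w=n$ letters and length $\ell(w)=\sum|a_i|$. Different words may represent the same group element. We have $\#w\le\ell(w)/2\le|w|\le\ell(w)$.

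On $U=U^+\cap\partial X$ the map $w$ has Lipschitz constant $O(e^{-|w|})$. The functions $\Theta_w$ and
\[r_w(\xi)=\beta_\xi(w^{-1}o)=|w|-2(w^{-1}o|\xi)=|w|+O(1)\]
have $\alpha$-H\"older seminorms on $U$ bounded independently of $w$. Here and below $\alpha>0$ is sufficiently small.

For $\cA\subset\cG$ and $\omega=(a_i)\in\cA^{\mathbb Z}$ set
\[x(\omega)=\lim a_0\cdots a_no,\qquad y(\omega)=\lim a_{-1}^{-1}\cdots a_{-n}^{-1}o.\]
Let $\Lambda^+$ and $\Lambda^-$ be the closures of the ranges of $x$ and $y$. Fix $x_*\in\Lambda^+$ and $y_*\in\Lambda^-$.

\begin{prop}\label{coding}
There are $\cA\subset\cG$, a probability measure $\nu$ absolutely continuous with respect to $\mu$ and with support $\Lambda^+$, and positive functions $p_a$ on $\Lambda^+$, $a\in\cA$, such that:
\begin{enumerate}[(1)]
\item $\sum_ap_a=1$ and $\nu=\sum_aa_*(p_a\nu)$;
\item the functions $\log p_a$ have uniformly bounded $\alpha$-H\"older seminorms;
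\item $\sum_ae^{\eps_0|a|}\sup p_a<\infty$ for some $\eps_0>0$;
\item each of $\Lambda^+,\Lambda^-$ is the closure of a relatively open subset of $\Lambda$.
\end{enumerate}
\end{prop}

The proof is in Section \ref{s:code}. Define $p_w$ by $p_{ww'}(\xi)=p_w(w'\xi)p_{w'}(\xi)$, and let $\PP$ be the shift invariant measure on $\cA^{\mathbb Z}$ with $\PP[w]=\int p_w\dd\nu$. Then $x$ has law $\nu$. Given the future $(a_i)_{i\ge0}$, the word $a_{-n}\cdots a_{-1}$ equals $w$ with probability $p_w(x)$. The seminorms of the functions $\log p_w$ are uniformly bounded, so
\begin{equation}\label{gibbs}
p_w\approx\PP[w],\qquad\PP[ww']\approx\PP[w]\,\PP[w'].
\end{equation}
Let $\QQ$ be the product of the law of the past and the law of the future.

\subsection{The factor map}
Let $v(y,x)$ be the vector of the geodesic $(y,x)$ at whose base point $\beta_x=0$. Put $v(\omega)=v(y(\omega),x(\omega))$ and $r(\omega)=r_{a_0}(x(\sigma\omega))$, where $\sigma$ is the shift. Let $\bar r=\int r\dd\PP$. Then $v(\sigma\omega)=a_0^{-1}g_{r(\omega)}v(\omega)$. So $(\omega,t)\mapsto g_tv(\omega)$ is a semiconjugacy from the suspension flow with roof $r$ to the geodesic flow on $\T^1(M)$.

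\begin{prop}\label{factor}
This map sends $\dd\PP\dd t/\bar r$ to $m_F$.
\end{prop}
\begin{proof}
We argue as in \cite{LP}. The image $m$ is an invariant probability measure. Since $\nu$ is absolutely continuous with respect to $\mu$, the point $x(\omega)$ is almost surely generic. So the time averages of $f\in C_c(\T^1(M))$ tend to $m_F(f)$, $m$-almost everywhere. Integrating gives $m(f)=m_F(f)$.
\end{proof}

\section{Coding of the limit set}\label{s:code}
Take a Lipschitz function $\varphi:\partial X\to[0,1]$ supported in $O^+$ with $\varphi(v_0^+)=1$. Define
\[\cA=\{a\in\cG:\ \inf\nolimits_{aU}\varphi\ge e^{-|a|/2}\},\qquad\cA_n=\{a\in\cA:\ n\le|a|<n+1\}.\]
If $a\in\cA_n$ and $\xi\in aU$, then $ao$ is at bounded distance from the point of $[o,\xi)$ at distance $n$ from $o$. So the sets $aU$, $a\in\cA_n$, have bounded overlap. Fix $\theta>0$ so small that, for all $n$,
\[\Phi_n:=\theta\sum_{a\in\cA_n}\varphi\circ a^{-1}\le\tfrac12.\]
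The Lipschitz constant of $\Phi_n$ is $O(e^n)$. Put $R_n=\varphi\prod_{k<n}(1-\Phi_k)$.

\begin{lem}[Exponential tail]\label{tail}
We have $\int R_n\dd\mu\ll e^{-cn}$.
\end{lem}
\begin{proof}
Let $\mathcal N$ be a very small ball about $v_0$ in $\T^1(X)$. Let $V$ be a Lipschitz function supported in the image of $\mathcal N$ in $\T^1(M)$, with $0\le V\le\min(1,\theta/2)$ and $V(v_0)>0$. Write $v_\xi$ for the initial vector of $[o,\xi)$.

Fix a small $\eps>0$, and let $n$ be large. Suppose that $\varphi(\xi)\ge e^{-\eps n/4}$ and that $g_tv_\xi\in\gamma\mathcal N$ for some $t\in[\eps n,n-2]$. Then $||\gamma|-t|\le1$. The points $\gamma^{-1}\xi$, $\gamma^{-1}o$ and $\gamma o$ are close to $v_0^+$, $v_0^-$ and $\xi$ respectively. So $\gamma\in\cG$ and $\varphi(\gamma^{-1}\xi)\ge1/2$. Moreover $\gamma U$ contains $\xi$ and has diameter $O(e^{-|\gamma|})$, so $\gamma\in\cA$. The ray spends time at most $1$ in $\gamma\mathcal N$. Therefore $\sum_{k<n}\Phi_k(\xi)\ge\int_{\eps n}^{n-2}V(g_tv_\xi)\dd t$. It follows that, for every $\xi$,
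\begin{equation}\label{Rn}
R_n(\xi)\le e^{-\eps n/4}+e^{\eps n+2}\exp\Big(-\int_0^nV(g_tv_\xi)\dd t\Big).
\end{equation}

For generic $\xi$ there is a first time $t\ge n$ at which $g_tv_\xi\in\operatorname{supp}V$. At that time the ray is within distance $1$ of some $\gamma o$, and $\int_0^nV(g_{t'}v_\xi)\dd t'=\int_o^{\gamma o}V+O(1)$. By the bound on shadows and Lemma \ref{drop},
\[\int\exp\Big(-\int_0^nV(g_tv_\xi)\dd t\Big)\dd\mu(\xi)\ll\sum_{|\gamma|\ge n-1}\exp\int_o^{\gamma o}(F-V)\ll e^{-c'n},\]
where $c'$ does not depend on $\eps$. Take $\eps<c'$ in \eqref{Rn}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coding}]
Since $R_n-R_{n+1}=R_n\Phi_n$, Lemma \ref{tail} gives
\[\varphi=\sum_n\sum_{a\in\cA_n}\theta R_n\cdot\varphi\circ a^{-1}\qquad\mu\text{-almost everywhere}.\]
For $a\in\cA_n$ put $\rho_a=\theta\,(R_n\circ a)\,e^{\Theta_a}$ on $U$, and let $\mathcal Lu=\sum_a\rho_a\cdot u\circ a$. Changing variables in the last identity gives $\int\mathcal Lu\cdot\varphi\dd\mu=\int u\varphi\dd\mu$.

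On $U$, the Lipschitz constant of $\log\varphi\circ a$ is $O(e^{-|a|/2})$, and that of $\log(1-\Phi_k)\circ a$ is $O(e^{k-n})$. So the functions $\log\rho_a$ have uniformly bounded H\"older seminorms. Hence
\[\sum_{a\in\cA_n}\sup\rho_a\ll\sum_{a\in\cA_n}\int\rho_a\varphi\dd\mu=\int(R_n-R_{n+1})\dd\mu\ll e^{-cn}.\]
The functions $\log\mathcal L^n1$ also have uniformly bounded H\"older seminorms, and $\int\mathcal L^n1\cdot\varphi\dd\mu$ does not depend on $n$. A limit of Ces\`aro means is therefore a positive H\"older function $h$ with $\mathcal Lh=h$. Put $p_a=\rho_a\cdot(h\circ a)/h$, and let $\nu$ be the normalization of $h\varphi\mu$. This gives (1)--(3).

By (1), the support of $\nu$ is $\Lambda^+$. So $\Lambda^+$ is the closure of $\Lambda\cap\{\varphi>0\}$. Next let $\xi\in\Lambda\cap O^-$. Pairs of fixed points of loxodromic elements are dense in $\Lambda\times\Lambda$, so there are $\gamma_k$ with $\gamma_ko\to v_0^+$ and $\gamma_k^{-1}o\to\xi$. They belong to $\cA$ for large $k$, whence $\xi\in\Lambda^-$. Thus $\bigcup_ww^{-1}(\Lambda\cap O^-)$ is contained in $\Lambda^-$. This set is open in $\Lambda$ and dense in $\Lambda^-$, which proves (4).
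\end{proof}

\section{Regular words}\label{s:reg}
\subsection{Contracting systems}
Call a compact subset $Z$ of a Euclidean space \emph{nondegenerate} if every $C^2$ function vanishing on $Z$ near a point $z\in Z$ has zero differential at $z$.

\begin{defn}
A \emph{contracting system} consists of a countable alphabet with lengths $\ell(a)\ge1$, a probability measure on infinite words, a compact convex body $B$ with $0$ in its interior, smooth embeddings $\pi_{u,w}:B\to B$ and compact sets $Z_u\subset\frac12B$. These are indexed by finite words and satisfy:
\begin{enumerate}[(S1)]
\item Given any initial word $u$, the next letters spell $w$ with probability at least $c(w)>0$, and the next letter $a$ satisfies $\EE(e^{\eps_0\ell(a)}\mid u)\le C$.
\item $\pi_{u,ww'}=\pi_{u,w}\circ\pi_{uw,w'}$, $\ \|D\pi_{u,w}\|_{C^K}\le C_Ke^{-\#w}$ for all $K$, and $\|(D\pi_{u,w})^{-1}\|\le e^{C\ell(w)}$.
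\item $\pi_{u,w}(Z_{uw})\subset Z_u$, and the $Z_u$ belong to a Hausdorff-compact family of nondegenerate sets. For each $r>0$ there is a finite set $\cW(r)$ of words such that, for all $u$ and $z\in Z_u$, some $\pi_{u,w}(B)$ with $w\in\cW(r)$ lies in the $r$-ball about $z$.
\end{enumerate}
\end{defn}

Write $\pi_u=\pi_{\emptyset,u}$ and $h_u=h\circ\pi_u$. An infinite word $\omega$ determines the point $z(\omega)\in Z_\emptyset$ common to the sets $\pi_u(B)$, where $u$ runs over its initial words. By (S1) there is $C_0$ such that
\begin{equation}\label{ld}
\PP(\text{the $n$ letters following $u$ have total length}>C_0n\mid u)\le e^{-n}.
\end{equation}
The extensions of a given word form a contracting system with the same constants. The product of two systems, whose letters are pairs, is also a contracting system.

For $y\in\Lambda^-$, the \emph{future system with reference $y$} is given by
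\[\pi_{u,w}(p)=\zeta(u^{-1}y,wp),\qquad Z_u=\zeta(u^{-1}y,\Lambda^+).\]
Here $z(\omega)=\zeta(y,x(\omega))$. Property (S1) follows from \eqref{gibbs} and Proposition \ref{coding}(3). Property (S2) follows from (G1), even with $e^{-|w|}$ in place of $e^{-\#w}$. The sets $\zeta(y',\Lambda^+)$ depend continuously on $y'\in\Lambda^-$, and they are nondegenerate by Proposition \ref{coding}(4) and the assumption on $\Lambda$. Finite sets $\cW(r)$ exist because the points $wx_*$, with $\#w$ large, are dense in $\Lambda^+$.

Reversing time gives the \emph{past system with reference $x\in\Lambda^+$}, for which $z(\omega)=\zeta(y(\omega),x)$. All constants are independent of the reference points. Below, ``the constants of the system'' include the compact family in (S3).

\subsection{Recurrence to regular words}
\begin{lem}\label{wronskian}
Let $Z$ be nondegenerate, let $K\ge D+1$, and let $h_1,\dots,h_D$ be of class $C^{K-1}$ near $Z$. If their $(K-2)$-jets are independent at some point of $Z$, then their $(D-1)$-jets are independent at some point of $Z$.
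\end{lem}
\begin{proof}
Put $\mathbf h=(h_1,\dots,h_D)$. Let $n_j(z)$ be the dimension of the span of the vectors $\partial^{\mathbf a}\mathbf h(z)$ with $|\mathbf a|\le j$, and let $n_{-1}=0$. By semicontinuity there is an open piece of $Z$ on which all $n_j$, $j\le K-2$, are constant and $n_{K-2}=D$.

Suppose that $n_j=n_{j+1}=n$ with $j+2\le K-2$. Shrinking the piece, choose a basis $\partial^{\mathbf a_1}\mathbf h,\dots,\partial^{\mathbf a_n}\mathbf h$ of the span with $|\mathbf a_i|\le j$. For $|\mathbf b|=j+1$, the $C^2$ function
\[\partial^{\mathbf a_1}\mathbf h\wedge\dots\wedge\partial^{\mathbf a_n}\mathbf h\wedge\partial^{\mathbf b}\mathbf h\]
vanishes on the piece. By nondegeneracy, so do its first derivatives. The terms in which one of the first $n$ factors is differentiated vanish because $n_{j+1}=n$. So the first derivatives of $\partial^{\mathbf b}\mathbf h$ lie in the span, and $n_{j+2}=n$. Hence $n_j$ increases strictly until it reaches $D$.
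\end{proof}

Let $E$ be a $D$-dimensional space of smooth functions on $B$, no nonzero element of which vanishes on an open set. Given $K$ and $C_1$, call a word $u$ \textbf{regular} if
\[\|h_u\|_{C^K}\le C_1|j^{D-1}h_u(p)|\qquad\text{for all }h\in E,\ p\in B.\]

\begin{prop}\label{regular}
Given $D,A\ge1$, there are $K\geq D+1$ and $C_1,C,c>0$, depending otherwise only on the constants of the system, with the following property. For every $E$ and $n$, the probability that
\begin{equation}\label{defect}
\|h\|_{C^K}\le e^{An}|j^{D-1}h(z(\omega))|\qquad\text{for all }h\in E,
\end{equation}
while no initial word $u$ of $\omega$ with $n\le\#u\le2n$ is regular, is at most $Ce^{-cn}$.
\end{prop}
\begin{proof}
We shall choose a large $K$ and then a large integer $L$. Put $\eta=e^{-(K-1)L}$. Call $u$ \emph{spanning} if there is $z\in Z_u$ such that $|j^{K-2}h_u(z)|\ge\eta\|h_u\|_{C^K}$ for all $h\in E$.

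\emph{Step 1: a spanning word has a regular extension by a word from a fixed finite set.} We claim that there is $\eta'>0$ such that, for each spanning $u$, some $z'\in Z_u$ satisfies $|j^{D-1}h_u(z')|\ge\eta'\|h_u\|_{C^K}$ for all $h\in E$.

If not, take a sequence of counterexamples. In each space $\{h_u:h\in E\}$ choose a basis in which the $C^K$ norm is within a factor $D$ of the Euclidean norm. Pass to a subsequence along which the bases converge in $C^{K-1}$ and the sets $Z_u$ converge to a set $Z$. The limit functions have independent $(K-2)$-jets at one point of $Z$, and dependent $(D-1)$-jets at every point of $Z$. This contradicts Lemma \ref{wronskian}.

The claimed inequality persists, with $\eta'/2$, on a ball of fixed radius $r$ about $z'$. Take $w\in\cW(r)$ with $\pi_{u,w}(B)$ in this ball. Since $\cW(r)$ is finite, (S2) shows that $uw$ is regular for a suitable $C_1$.

\emph{Step 2: many words are spanning.} Let $u_i$ be the initial word with $iL$ letters, for $0\le i\le i_*=\lfloor2n/L\rfloor$. Let $v_i$ be the volume of $\{h\in E:\|h_{u_i}\|_{C^K}\le1\}$. If $\#w=L$ and $z\in\pi_{u,w}(B)$, then Taylor's formula at $z$ and the chain rule give
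\begin{equation}\label{LY}
\|h_{uw}\|_{C^K}\le C_K\big(|j^{K-2}h_u(z)|+\eta\|h_u\|_{C^K}\big).
\end{equation}
Indeed, the $l$-th derivative of $h_u$ enters multiplied by $O_K(e^{-lL})$, and $\pi_{u,w}(B)$ has diameter $O(e^{-L})$.

In particular $v_{i+1}\ge c_Kv_i$, where $c_K$ does not depend on $L$. If $u_i$ is not spanning, apply \eqref{LY} at a point of $\pi_{u,w}(Z_{uw})\subset Z_u$, where $u=u_i$ and $uw=u_{i+1}$. We find $h$ whose norm is multiplied by at most $2C_K\eta$. By convexity of the unit balls, $v_{i+1}\ge c_K\eta^{-1}v_i$, after decreasing $c_K$.

On the other hand, (S2) shows that composition with $\pi_u$ reduces $(D-1)$-jets by a factor of at most $e^{C_D\ell(u)}$. Assume \eqref{defect} and $\ell(u_{i_*})\le2C_0n$. The latter fails with probability $O(e^{-cn})$ by \eqref{ld}. Then $v_{i_*}\le C_Ke^{C_2n}v_0$, where $C_2$ depends on $D$ and $A$ \emph{but not on $K$ or $L$}. If $N$ of the words $u_i$ with $i<i_*$ are not spanning, we get
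\[N(K-1)L\le C_2n+(2n/L)\log(1/c_K)+O_K(1).\]
Choose $K\geq D+1$ with $K-1\ge8C_2$, and then $L$ with $\log(1/c_K)\le(K-1)L/16$. Then $N\le n/(4L)+O(1)$. So for large $n$, at least $n/(2L)$ of the $u_i$ with $n\le iL\le2n$ are spanning.

\emph{Step 3.} Being spanning depends only on the word. By Step 1 and (S1), each spanning word is followed by a regular one within a bounded number of letters, with conditional probability at least $c$. Step 2 provides $c'n$ successive such trials on disjoint blocks of letters. They all fail with probability at most $(1-c)^{c'n}$.
\end{proof}

\section{Dolgopyat-type spectral estimate}\label{s:dol}
\subsection{Cancellation for polynomial phases}
Consider a past system and a future system, with the product measure. Let $E$ be the space of real polynomials on $\R^d$ of degree at most $K_0$, and let $D=\dim E$. Take $K,C_1$ from Proposition \ref{regular}, for some $A\geq1$. The constants of this subsection depend on $K_0$ and $A$. We identify a word $I$ with its cylinder and put
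\[|h|_I=\max_{1\le|\mathbf a|\le K}\sup_B|\partial^{\mathbf a}h_I|.\]
Since $B$ is small, $|h(z(\omega))-h(z(\omega'))|\le|h|_I$ for $\omega,\omega'\in I$.

\begin{lem}\label{children}
There are $c_1,p_1>0$ such that the following holds for every $\lambda\in(0,1/4]$. Each regular word $I$ is partitioned, up to a null set, into regular extensions, called its children, with two properties.
\begin{enumerate}[(a)]
\item For each child $I'$ and all $h\in E$, $\ e^{-s(I')}|h|_I\le|h|_{I'}\le\lambda|h|_I$. Given $I$, the variable $s(I')$ has an exponential moment bounded uniformly in $I$.
\item For each $h\in E$ there are two sets of children, each of conditional probability at least $p_1$, such that $|h(z(\omega))-h(z(\omega'))|\ge c_1|h|_I$ for all $\omega$ in the first and $\omega'$ in the second.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that the oscillation of $h_I$ on $Z_I$ is at least $2c_1|h|_I$, for some $c_1>0$. Otherwise subtract constants, normalize, and pass to a limit. This gives a $C^{K-1}$ function which vanishes on a nondegenerate set and, by regularity, has nonzero $(D-1)$-jet there. But repeated use of nondegeneracy shows that all its derivatives of order at most $K-2$ vanish on that set.

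By (S3), there are then $w,w'$ in a fixed finite set $\cW$ such that the values of $h_I$ on $\pi_{I,w}(B)$ and $\pi_{I,w'}(B)$ differ by at least $c_1|h|_I$. Let $p_1=\min_{w\in\cW}c(w)$.

Define the children to be the shortest regular extensions $Iw$ with $\#w\ge L_0$. If $L_0$ is large, then (b) holds, and (S2) gives the upper bound in (a). Apply the regularity of $I$ to $h$ minus a suitable constant. With (S2), this gives the lower bound in (a) with $s=C\ell(w)$. Finally, since $I$ is regular, its extensions satisfy \eqref{defect} for large $n$. So $\#w$ has an exponential tail by Proposition \ref{regular}, and so does $\ell(w)$ by \eqref{ld}.
\end{proof}

From now on we also write $y$ for a past and $x$ for a future. For $\Phi\in E\otimes E$, a past word $I$ and a future word $J$, set
\[N(I,J)=\max_{1\le|\mathbf a|,|\mathbf b|\le K}\ \sup_{B\times B}\big|\partial_q^{\mathbf a}\partial_p^{\mathbf b}\,[\Phi(\pi_Iq,\pi_Jp)]\big|.\]

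\begin{prop}\label{fup}
If $I_0,J_0$ are regular and $f,g$ are measurable with $|f|,|g|\le1$, then
\[\big|\EE\big(e^{i\Phi(z(y),z(x))}g(y)f(x)\mid I_0\times J_0\big)\big|\le CN(I_0,J_0)^{-c}.\]
\end{prop}
\begin{proof}
All words in this proof are descendants of $I_0$ or $J_0$, for a value of $\lambda$ chosen in Step 2. Passing to a child in either argument multiplies $N$ by a number in $[e^{-s},\lambda]$.

\emph{Step 1: majorants.} For a complex linear functional $\xi$ on $E$, let $\Phi_\xi(q)=\xi(\Phi(q,\cdot))$. Put $\|\xi\|_I=|\Phi_\xi|_I$ and $\phi_y(\xi)=\Phi_\xi(z(y))$. Choose a point $y_I\in I$ for each $I$, and define
\[f_I(\xi)=\EE\big(g(y)e^{i(\phi_y-\phi_{y_I})(\xi)}\mid I\big),\qquad M_I(\xi)=\sup_{\xi'}|f_I(\xi+\xi')|e^{-2\|\xi'\|_I}.\]
In $M_I$, the argument $\xi$ is real and $\xi'$ is complex. Then $M_I\le1$, and $\log M_I$ is $2$-Lipschitz for $\|\cdot\|_I$. Cauchy's estimate on complex lines gives, with an absolute constant,
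\begin{equation}\label{cauchy}
|f_I(\xi+\xi')-f_I(\xi)|\le C\|\xi'\|_IM_I(\xi)\qquad\text{if }\|\xi'\|_I\le1.
\end{equation}

Index the children of $I$ by $k$, and let $p_k$ be their conditional probabilities. Then $f_I=\sum p_kF_k$, where $F_k=e^{i(\phi_{y_k}-\phi_{y_I})}f_k$. Put $m_I^2=\sum p_kM_k^2$. Since $\lambda\le1/4$,
\[|f_I(\xi+\xi')|\le e^{\frac32\|\xi'\|_I}m_I(\xi).\]
Hence $M_I\le m_I$. Moreover, for each $\eta\in(0,1)$ there is $\eta'>0$ such that
\begin{equation}\label{gain}
|f_I(\xi)|^2\le(1-\eta)m_I(\xi)^2\quad\Longrightarrow\quad M_I(\xi)^2\le(1-\eta')m_I(\xi)^2.
\end{equation}
To see this, use \eqref{cauchy} when $\|\xi'\|_I\le c\eta$, and the spare factor $e^{-\|\xi'\|_I/2}$ otherwise.

\emph{Step 2: cancellation at one scale.} Let $\xi_x$ be evaluation at $z(x)$. We claim that for each $N_0\in(0,1)$ there is $\eta>0$ with the following property. Whenever $N(I,J)\in[N_0,1]$, there is a set of children of $J$, of conditional probability at least $p_1$, on which $|f_I(\xi_x)|^2\le(1-\eta)m_I(\xi_x)^2$. We call these children \emph{selected} for $(I,J)$.

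Apply Lemma \ref{children}(b) to $J$ and to the polynomial $\partial_q^{\mathbf a}[\Phi(\pi_Iq,\cdot)]$, with $\mathbf a$ and $q$ realizing $N(I,J)$. This gives two sets of children. If the claim fails on both, pick a point in each where it fails, and let $\xi,\xi'$ be the corresponding functionals. Then
\[t:=\|\xi'-\xi\|_I\in[c_1N_0,1].\]
Scale so that $m_I(\xi)=1$. Then $m_I(\xi')^2\le3$. We have the identity
\[m_I^2-|f_I|^2=\sum p_k\big(M_k^2-|F_k|^2\big)+\sum p_k|F_k-f_I|^2,\]
in which every term is nonnegative. Its left side is less than $\eta$ at $\xi$ and less than $3\eta$ at $\xi'$.

Now apply Lemma \ref{children}(b) to $I$ and $\Phi_{\xi'-\xi}$. By Markov's inequality, each of the two resulting sets contains a child $k$ with
\[M_k(\xi)^2-|F_k(\xi)|^2+|F_k(\xi)-f_I(\xi)|^2+|F_k(\xi')-f_I(\xi')|^2\le4\eta/p_1.\]
For small $\eta$ this gives $M_k(\xi)\le2$, while $|f_I(\xi)|\ge1/2$. By \eqref{cauchy}, $f_k(\xi')=f_k(\xi)+O(\lambda t)$. Therefore, for both children $k=k_1,k_2$,
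\[f_I(\xi')=e^{i(\phi_{y_k}-\phi_{y_I})(\xi'-\xi)}f_I(\xi)+O\big(\lambda t+\sqrt{\eta/p_1}\big).\]
The number $\vartheta=(\phi_{y_{k_1}}-\phi_{y_{k_2}})(\xi'-\xi)$ satisfies $c_1t\le|\vartheta|\le1$. So
\[c_1t/2\le|e^{i\vartheta}-1|\le C\big(\lambda t+\sqrt{\eta/p_1}\big),\]
where $C$ is absolute. Fix $\lambda\leq\min(1/4,c_1/(4C))$. For $\eta$ small in terms of $N_0$, this is a contradiction.

\emph{Step 3: iteration.} Let $\chi_I(x)=1-\eta'$ if $x$ lies in a child selected for some $(I,J)$, and $\chi_I(x)=1$ otherwise. By \eqref{gain}, $M_I(\xi_x)^2\le\chi_I(x)\sum p_kM_k(\xi_x)^2$. Let $I_i$ and $J_j$ be the successive descendants containing $y$ and $x$. Then
\begin{equation}\label{product}
\EE_x|f_{I_0}(\xi_x)|^2\le\EE_y\,\EE_x\prod_{i\geq0}\chi_{I_i}(x).
\end{equation}
We may assume that $T=\log N(I_0,J_0)$ is large. Put $n_1=\lfloor c_2T\rfloor$. By Lemma \ref{children}(a) and the exponential Chebyshev inequality, we can choose $c_2$ small and then $s_0$ large so that
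\begin{equation}\label{budget}
\sum_{1\le j\le n_1}s(J_j)<T,\qquad\sum_{1\le i\le T+1}(s(I_i)+1)\mathbf 1_{s(I_i)>s_0}\le n_1/2
\end{equation}
outside a set of probability $O(e^{-cT})$. Take $N_0=e^{-s_0}$, and fix $y$ satisfying the second inequality.

If $N(I_0,J_j)>1$, let $i(j)\le T+1$ be the first $i$ with $N(I_i,J_j)\le1$. Call $j$ \emph{matched} if moreover $s(I_{i(j)})\le s_0$. This property is determined by $J_j$, and it implies $N(I_{i(j)},J_j)\in[N_0,1]$. If $i(j)=i$, then $1<N(I_{i-1},J_j)\le e^{s(I_i)}$. Hence each $i$ equals $i(j)$ for at most $s(I_i)+1$ values of $j$. So under \eqref{budget}, at least $n_1/2$ indices $j\le n_1$ are matched.

At a matched index, $J_{j+1}$ is selected for $(I_{i(j)},J_j)$ with conditional probability at least $p_1$. By Azuma's inequality, this happens at least $p_1n_1/4$ times, outside a set of probability $O(e^{-cT})$. Each $i$ accounts for at most $s_0+1$ of these times. So \eqref{product} is $O(e^{-cT})$, and the Cauchy--Schwarz inequality finishes the proof.
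\end{proof}

\subsection{Cancellation for the Gromov product}
A \emph{rectangle} is the product of a past cylinder and a future cylinder.

\begin{prop}\label{gromov}
There is $c>0$ such that for all large $|b|$ there are disjoint rectangles $R$, of total $\QQ$-measure at least $1-|b|^{-c}$, whose future words have at least $c\log|b|$ letters, and such that for all $|f|,|g|\le1$,
\[\big|\EE_\QQ\big(e^{ib\Delta(y,x)}g(y)f(x)\mid R\big)\big|\le|b|^{-c}.\]
\end{prop}
\begin{proof}
We may assume $b>0$. Put $n=\lceil\log b\rceil$ and fix a small $\eps>0$. The constants in exponents of the form $C\eps n$ will not depend on $\eps$. ``Typically'' means outside a set of measure $O(e^{-cn})$, where $c$ may depend on $\eps$. For a nonempty word $w$ and $q,p\in B$, put
\[d_w(q,p)=d(q,wp),\qquad G_w=\partial_q\partial_pd_w,\]
and let $|G_w|$ be the Hilbert--Schmidt norm.

\emph{Step 1: choice of scale.} Typically the first $n$ future letters have length at most $\eps n$ each and total length at most $C_0n$. Let $w$ be an initial word of the future. The geodesic $(y,x)$ crosses $S$ at $q_0=\zeta(y,x)$, and crosses $wS$ at $wp_0$, where $p_0=\zeta(w^{-1}y,w^{-1}x)$. By (G2), adding one of these letters to $w$ divides $|G_w(q_0,p_0)|$ by at most $Ce^{C\eps n}$. So there is $w$ with $\#w\le n$ and
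\begin{equation}\label{scale}
b^{-0.9}\le|G_w(q_0,p_0)|\le b^{-0.8}.
\end{equation}
By (G2) again, $|w|\ge c_0n$, with $c_0$ independent of $\eps$.

\emph{Step 2: $|G_w|$ is nearly constant around $(q_0,p_0)$.} Condition on an initial word $w$ with $\ell(w)\le C_0n$. Consider the product of the past system with reference $wx_*$ and the future system with reference $w^{-1}y_*$. The latter carries the conditional law of the letters after $w$. The point $z(\omega)$ of this product is within $O(e^{-|w|})$ of $(q_0,p_0)$.

The function $|G_w|^2$ is bounded in every $C^K$, uniformly in $w$, and is at least $e^{-Cn}$ on $B\times B$. Apply Proposition \ref{regular} to its span, with $D=1$, $A=2C/\eps$, and $\lceil\eps n\rceil$ in place of $n$. With \eqref{ld}, we typically get a regular initial word of length at most $C\eps n$. On the image of $B\times B$ under this word, $|G_w|$ varies by a bounded factor. By (S2), this image contains a ball of radius $2e^{-C_3\eps n}$ about $z(\omega)$.

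Sum the exceptional measures over $\#w\le n$, and take $C_3\eps<c_0/2$. Typically, the word $w$ of Step 1 then satisfies
\begin{equation}\label{harnack}
b^{-0.9}\ll|G_w|\ll b^{-0.8}\quad\text{on the ball of radius $e^{-C_3\eps n}$ about }(q_0,p_0).
\end{equation}

Put $L=\lceil2C_3\eps n\rceil$. Let $u$ consist of the first $L$ letters of the past, and $v$ of the $L$ future letters after $w$. Typically $\ell(u),\ell(v)\le C_0L$. To each point $(y_0,x_0)$ with all these typical properties we attach the rectangle $R=[u]\times[wv]$. Any two such rectangles are nested or disjoint, and we keep the maximal ones. It remains to prove the estimate on one of them.

\emph{Step 3: a smooth phase.} For $(y,x)\in R$ put
\[q(y)=\zeta(y,x_0),\qquad p(x)=\zeta(w^{-1}y_0,w^{-1}x).\]
These are the points $z(\cdot)$ of the past system with reference $x_0$ and of the future system with reference $w^{-1}y_0$. They are within $O(e^{-L})$ of $q_0$ and $p_0$.

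Consider the broken geodesic through $y,\ q(y),\ wp(x),\ x$. Its last piece lies on $(y_0,x)$, and this geodesic crosses $S$ at a point $q'$ within $O(e^{-|w|})$ of $q_0$. So its turning angle at $wp(x)$ is the angle between the geodesics arriving there from $q(y)$ and from $q'$. Both are uniformly transverse to $wS$. Hence, by \eqref{harnack}, the angle is
\[\ll|\partial_pd_w(q(y),p(x))-\partial_pd_w(q',p(x))|\ll b^{-0.8}.\]
By symmetry the same bound holds at $q(y)$. Now (G3) gives
\[b\Delta(y,x)=b\beta_y(q(y))+b\,d_w(q(y),p(x))+b\beta_x(wp(x))+O(b^{-0.6}).\]
The first and third terms can be absorbed into $g$ and $f$.

\emph{Step 4: a polynomial phase.} Fix $K_0=K_0(\eps)$ with $(K_0-1)L\ge3n$. Let $\Phi$ be the Taylor polynomial of $b\,d_w$ of degree $K_0$ at $(q_0,p_0)$. By (G1), on $\pi_u(B)\times\pi_v(B)$ the function $b\,d_w-\Phi$ and its mixed Hessian are $O(b^{-2})$. In particular $|\partial_q\partial_p\Phi|\gg b^{0.1}$ there.

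The $(D-1)$-jet of $h\in E$ at any point controls $\|h\|_{C^K}$. So (S2) gives $\|h_u\|_{C^K}\le C_Ke^{C_DC_0L}|j^{D-1}h_u|$ everywhere on $B$, and likewise for $v$. Apply Proposition \ref{regular} to the extensions of $u$ and of $v$, with $A=C_DC_0+1$ and $L$ in place of $n$, and use \eqref{ld}. Up to conditional measure $O(e^{-cL})$, the rectangle $R$ is partitioned into products $I_0\times J_0$ of regular words, each of length at most $3C_0L$. For these, (S2) gives
\[N(I_0,J_0)\gg b^{0.1}e^{-C\eps n}\ge b^{0.05},\]
provided that $\eps$ was chosen small enough. Proposition \ref{fup} now applies to each product.
\end{proof}

\subsection{Twisted transfer operators}
On $C^\alpha(\Lambda^+)$ define
\[L_su(\xi)=\sum_{a\in\cA}p_a(\xi)e^{-sr_a(\xi)}u(a\xi),\qquad\|u\|_b=\|u\|_\infty+|u|_\alpha/|b|\quad(|b|\ge1).\]
Proposition \ref{coding} has the following standard consequences; see \cite{AGY} for the method. The family $L_s$ is holomorphic on a strip about the imaginary axis, and $\|L_s\|_b\le C$ there for $|s-ib|\le1$. The operator $L_0$ has a spectral gap, with $\|L_0^Nu-\nu(u)\|_\infty\ll e^{-cN}\|u\|_{C^\alpha}$. Finally,
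\begin{equation}\label{LY2}
|L_{ib}^Nu|_\alpha\ll(1+|b|)\|u\|_\infty+e^{-\alpha N}|u|_\alpha.
\end{equation}

\begin{prop}\label{resolvent}
There is $\sigma_0>0$ such that $(1-L_s)^{-1}$ is meromorphic on $|\Re s|\le\sigma_0$, with norm $O(|s|^C)$ for large $|s|$. Its only pole is simple, lies at $0$, and has residue $u\mapsto\nu(u)/\bar r$.
\end{prop}
\begin{proof}
Let $|b|$ be large, $\|u\|_b\le1$ and $N\ge C_4\log|b|$, with $C_4$ large. Put $w=a_{-N}\cdots a_{-1}$. For a suitable function $f$ of modulus one,
\[\int|L_{ib}^Nu|\dd\nu=\EE_\QQ\Big(\frac{p_w(x)}{\PP[w]}e^{-ibr_w(x)}u(wx)f(x)\Big).\]
Replace $r_w(x)$ by $|w|+\Delta(y,x)$ and $u(wx)$ by $u(wx_*)$. This costs $O(|b|e^{-\alpha N})$. The factor $p_w(x)/\PP[w]$ is bounded. On each rectangle of Proposition \ref{gromov} it is a function of the past alone, up to $O(|b|^{-c})$. That proposition therefore gives
\[\int|L_{ib}^Nu|\dd\nu\ll|b|^{-c}.\]
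Since $|L_{ib}^{2N}u|\le L_0^N|L_{ib}^Nu|$, the spectral gap and \eqref{LY2} give $\|L_{ib}^{2N}u\|_\infty\ll|b|^{-c}$. Another use of \eqref{LY2} gives
\begin{equation}\label{dolg}
\|L_{ib}^{3N}\|_b\ll|b|^{-c}.
\end{equation}

Take $N=\lceil2C_4\log|b|\rceil$. The function $s\mapsto\log\|L_s^{3N}\|_b$ is subharmonic on a disc of fixed radius about $ib$. It is at most $C\log|b|$ on the disc, and at most $C-c\log|b|$ on its vertical diameter. Apply the two constants theorem to the two half-discs. We get $\|L_{\sigma+ib}^{3N}\|_b\le1/2$ for $|\sigma|\le\sigma_0$, where $\sigma_0$ is independent of $b$. Hence $\|(1-L_{\sigma+ib})^{-1}\|_b\le2\sum_{j<3N}C^j\ll|b|^{C'}$.

By \eqref{LY2}, each $L_{ib}$ has essential spectral radius less than $1$. Suppose that $L_{ib}u=u\ne0$ with $b\ne0$. Then $|u|\le L_0|u|$, so $|u|$ is constant and $e^{-ibr_a}u\circ a=u$ for all $a$. Thus $L_{ikb}u^k=u^k$ for every $k\geq1$, contradicting \eqref{dolg}. Near $s=0$ the leading eigenvalue of $L_s$ is simple and equals $1-\bar rs+O(s^2)$. The proposition follows by compactness, after decreasing $\sigma_0$.
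\end{proof}

\section{Exponential mixing}\label{s:mix}
\begin{proof}[Proof of Theorem \ref{main}, (i)$\Rightarrow$(ii)]
The measure $m_F$ is finite by (P2). Let $\|f_j\|_{\rm Lip}\le1$ and $m_F(f_1)=0$, and put $\rho(T)=\int f_1\cdot f_2\circ g_T\dd m_F$. For $\tau\ge0$, define functions on the suspension which depend only on the future:
\[A_j(x,t)=f_j\big(g_{\tau+t}v(y_*,x)\big),\qquad0\le t<r.\]
The vectors $v(y_*,x)$ and $v(y,x)$ lie on one strong stable leaf, at bounded distance. So $A_j$ is within $O(e^{-\tau})$ of the lift of $f_j\circ g_\tau$. Subtract from $A_1$ its mean, which is $O(e^{-\tau})$. By Proposition \ref{factor}, the correlation of $A_1$ and $A_2$ at time $T$ is $\rho(T)+O(e^{-\tau})$.

The points that do not reach the roof by time $T$ contribute $O(e^{-cT})$, by Proposition \ref{coding}(3). Let $\rho_+(T)$ be the remaining contribution. Summing over the number of crossings of the roof, we find that its Laplace transform for $\Re s>0$ is
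\[\hat\rho_+(s)=\frac1{\bar r}\,\EE\Big(\big((1-L_s)^{-1}u_s\big)(x)\int_0^{r}e^{-st}A_2(x,t)\dd t\Big),\]
where
\[u_s(\xi)=\sum_ap_a(\xi)\int_0^{r_a(\xi)}e^{-s(r_a(\xi)-t)}A_1(a\xi,t)\dd t.\]
At time $r_a(\xi)$, the orbit of $v(y_*,a\xi)$ is at $a\,v(a^{-1}y_*,\xi)$, which is H\"older in $\xi$ uniformly in $a$. Flowing backwards along a weak unstable leaf increases distances by at most a bounded factor, and flowing forwards for time $\tau$ increases them by at most $O(e^{C\tau})$. So, after decreasing $\sigma_0$, we have $\|u_s\|_{C^\alpha}\ll(1+|s|)e^{C\tau}$ for $|\Re s|\le\sigma_0$.

Since $A_1$ has mean zero, $\nu(u_0)=0$. By Proposition \ref{resolvent}, $\hat\rho_+$ is holomorphic on this strip and is $O(e^{C\tau}(1+|s|)^C)$ there. Let $k_\eta$ be a smooth bump of integral one, rescaled to $[-\eta,\eta]$. Shifting the inversion integral to $\Re s=-\sigma_0$ gives $|\rho_+*k_\eta(T)|\ll e^{C\tau}\eta^{-C}e^{-\sigma_0T}$. As $\rho$ is Lipschitz,
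\[|\rho(T)|\ll\eta+e^{-\tau}+e^{-cT}+e^{C\tau}\eta^{-C}e^{-\sigma_0T}.\]
Take $\tau=\eps T$ and $\eta=e^{-\eps T}$ with $\eps$ small.
\end{proof}

\section{Necessity of the pressure gap}\label{s:conv}
\begin{proof}[Proof of Theorem \ref{main}, (ii)$\Rightarrow$(i)]
Write $m=m_F$. By approximation, (ii) holds for H\"older functions with a smaller rate. Use the coordinates $(y,x,t)\mapsto g_tv(y,x)$ on a small box about $v_0$ that embeds in $\T^1(M)$. Let $V=\varphi(x)\psi(y,t)$, where $\varphi,\psi\ge0$ are H\"older, positive at $v_0$, and supported well inside the box. Scale $V$ so that $m(V)=1$. Put
\[Q_T=\exp\Big(-\int_0^TV\circ g_t\dd t\Big),\qquad G(T)=m(Q_T).\]
By invariance, $G(T)$ is also the integral of $\exp(-\int_{-T}^0V\circ g_t\dd t)$. Differentiating this expression gives $-G'(T)=m(VQ_T)$.

\emph{Step 1: mixing with a relative error.} We claim that for all $u,T\ge0$,
\begin{equation}\label{relative}
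\Big|\int V\circ g_{-u}\cdot VQ_T\dd m-m(VQ_T)\Big|\ll e^{-cu}\,m(VQ_T).
\end{equation}
We use the thickening argument of Margulis. Fix $x_1\in\operatorname{supp}\varphi$, and let $H(y,t)$ be a H\"older function supported in $\operatorname{supp}\psi$. Put $\theta=\Delta(y,x_1)-\Delta(y,x)$. Then $(y,x,t+\theta)$ lies on the strong unstable leaf of $(y,x_1,t)$. Apply (ii) to $V$ and to the function
\[H(y,t-\theta)\,\frac{\varphi(x)}{\varrho(y,x)\mu(\varphi)}.\]
Since $g_{-u}$ contracts strong unstable leaves, we obtain
\[\int V(g_{-u}(y,x_1,t))\,H\dd\mu^-\dd t=\int H\dd\mu^-\dd t+O(e^{-cu}\|H\|_{C^\alpha}).\]
Take for $H$ the restriction of $\varrho VQ_T$ to $x=x_1$. On this weak stable leaf, $\log Q_T$ has H\"older seminorm bounded uniformly in $T$ and $x_1$. Therefore
\[\|H\|_{C^\alpha}\ll\varphi(x_1)\inf\nolimits_{x=x_1}Q_T\ll\int H\dd\mu^-\dd t.\]
Integrating over $x_1$ proves \eqref{relative}.

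\emph{Step 2: a renewal inequality.} We have the identity
\[1=Q_T+\int_0^T(VQ_{T-u})\circ g_u\dd u.\]
Integrate it against $m$ and against $Vm$, subtract, and use \eqref{relative}. This gives
\[G(T)\le-G'(T)+C\int_0^Te^{-cu}\big(-G'(T-u)\big)\dd u.\]
For $0<\eps<c/2$, multiply by $e^{\eps T}$ and integrate over $[0,R]$. With $C'$ independent of $\eps$ and $R$,
\[\int_0^Re^{\eps T}G\dd T\le C'\int_0^Re^{\eps T}(-G')\dd T\le C'+C'\eps\int_0^Re^{\eps T}G\dd T.\]
For $\eps<1/(2C')$ the left side is bounded in $R$. Since $G$ is decreasing, $G(T)\ll e^{-\eps T}$.

Let $\mathcal K\subset M$ be the closed unit ball about the image of $o$. Its interior meets a closed geodesic, because periodic orbits are dense in $\Omega$. The vectors avoiding $\mathcal K$ during $[T_0,T]$ have measure at most $G(T-T_0)$. So $F$ is SPR by (P3).
\end{proof}

\section{Arithmetic length spectrum}\label{s:ex}
We prove Theorem \ref{example}. The gradient lines of a function with unit gradient are geodesics, and their lengths are increments of the function. We shall arrange that every closed geodesic is a concatenation of such lines.

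\subsection{The hyperbolic model}
Write the metric of $\mathbb H^3$ as $\mathrm dy^2+\cosh^2y\,(\mathrm dx^2+\cosh^2x\,\mathrm dt^2)$, with $(t,x,y)\in\R^3$, and set
\[f=t+\log\cosh x-\log\cosh y.\]
Then $|\mathrm df|^2=\tanh^2y+(\tanh^2x+\cosh^{-2}x)/\cosh^2y=1$. On the plane $x=0$, the function $-f$ is a Busemann function of the point $t=+\infty$. On the plane $y=0$, the function $f$ is a Busemann function of the point $t=-\infty$. Along the axis $x=y=0$, the Hessian of $f$ in $(x,y)$ is $\operatorname{diag}(1,-1)$.

Take two copies $H,H'$ of $\mathbb H^3$, each containing an ideal triangle with vertices numbered $1,2,3$. For each $i$, choose coordinates as above whose axis passes through the center of the triangle at $t=0$, as follows.
\begin{itemize}
\item On $H$, the triangle lies in $x=0$ and its $i$-th vertex is $t=+\infty$. Put $u_i=f-c_0$.
\item On $H'$, the triangle lies in $y=0$ and its $i$-th vertex is $t=-\infty$. Put $u_i=-f-c_0$.
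\end{itemize}
Orient a side from vertex $j$ to vertex $i$, and let $s$ be arclength from its midpoint (the point nearest the center). By symmetry, one choice of $c_0$ gives $u_i=s=-u_j$ on every side. Along the side use the parallel normal frame whose first vector is tangent to the triangle. In both copies,
\[\operatorname{Hess}(-u_j)\to\operatorname{diag}(1,-1)\ \ (s\to-\infty),\qquad\operatorname{Hess}u_i\to\operatorname{diag}(-1,1)\ \ (s\to+\infty).\]
Each of these Hessians solves the Riccati equation $U'+U^2=\mathrm{Id}$.

\subsection{A conformal perturbation}
Rotate $\operatorname{diag}(1,-1)$ through the angle $\pi/2$ at speed at most $\eps$, and join this path to the two Hessians far out. We obtain $s_0$ and symmetric matrices $U(s)$ such that:
\begin{itemize}
\item $U=\operatorname{Hess}(-u_j)$ for $s\le-s_0$, and $U=\operatorname{Hess}u_i$ for $s\ge s_0$;
\item $U=\operatorname{diag}(1,-1)+O(\eps)$ in the rotating frame, and $U'+U^2=\mathrm{Id}+O(\eps)$.
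\end{itemize}
In Fermi coordinates $(s,z)$ about the side, choose a smooth function
\[\phi=s+\tfrac12\langle U(s)z,z\rangle+O(|z|^3)\]
equal to $-u_j$ for $s\le-s_0$ and to $u_i$ for $s\ge s_0$. For the opposite orientation of the side use $-\phi$. Then
\[|\mathrm d\phi|^2-1=\langle(U'+U^2-\mathrm{Id})z,z\rangle+O(|z|^3),\]
and the left side vanishes for $|s|\ge s_0$.

Let $\chi$ be a cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Multiply the metric by
\[1+\chi(|z|/r)\,(|\mathrm d\phi|^2-1).\]
For small $r$, this factor is $1+O(\eps)$ in $C^2$, and its perturbation is supported in a compact tube at positive distance from the other sides and their tubes. Do this for all six sides. The new curvature is $-1+O(\eps)$. In a neighborhood of fixed radius of each side, the corresponding $\phi$ has unit gradient for the new metric. The side is one of its gradient lines, and the transverse linearization along it is $z'=U(s)z$.

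\subsection{Closed geodesics}
Now take $L$ large. For each $i$, delete $\{t>L\}$ from $H$ and $\{t<-L\}$ from $H'$, and glue the two boundary planes by $(t,x,y)\mapsto(t-2L,x,y)$. The resulting manifold $M$ is a compactly supported perturbation of a hyperbolic Schottky manifold. It is convex cocompact, and retracts onto the graph with two vertices joined by three edges. Across the $i$-th gluing plane, the two functions $u_i$ have constant sum
\[\ell=2L-2c_0.\]
So their gradients fit together, up to sign.

Every nontrivial free homotopy class is represented by a cyclically reduced closed path in the graph, say with $k$ edges. It determines a cyclic chain of $k$ oriented sides, with jumps of size $O(e^{-L})$ at the gluing planes. The fields $\nabla\phi$ form one unit geodesic vector field along this chain.

Cut the chain into pieces of lengths between $1$ and $2$. The Poincar\'e maps along the pieces are defined on discs of fixed radius, with $C^2$ bounds independent of $L$ and $k$. They send centers to centers up to $O(e^{-L})$. In the rotating frames, their derivatives at the centers are $\operatorname{diag}(\pm e^\tau,\pm e^{-\tau})+O(\eps+e^{-L})$, with $\tau\in[1,2]$. This also holds at the jumps, where both frames are close to the eigenframe of $\operatorname{Hess}f$ on the axis.

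For small $\eps$ and large $L$, the shadowing lemma for hyperbolic sequences of maps gives a closed orbit of the vector field within $O(e^{-L})$ of the chain. This orbit is a closed geodesic in the given class, hence the only one. Its length is the sum of the increments of the functions $\phi$. Along one side the increment is the value of $u_i$ at the exit plus the value of $u_j$ at the entry. Grouping these terms by gluing planes, we find that the length is exactly $k\ell$.

Thus all lengths lie in $\ell\,\mathbb Z$. By \cite{Da}, the flow on $\Omega$ is not topologically mixing. Gibbs measures have support $\Omega$, so none of them is mixing. Since $\Omega$ is compact, every potential is SPR. Replacing $\eps$ by a small multiple of it completes the proof of Theorem \ref{example}.\qed

\end{document}
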